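# The Bollobás–Erdős conjecture on properly coloured Hamilton cycles holds for large n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bollobás and Erdős conjectured in 1976 that if the edges of $K_n$ are coloured so that every vertex meets fewer than $\lfloor n/2\rfloor$ edges of each colour, then there is a properly coloured Hamilton cycle. We prove this for all sufficiently large $n$. The bound is best possible for every such $n$.

## 1. Introduction

A subgraph of an edge-coloured graph is *properly coloured* if adjacent edges have different colours. Let $\Delta_{\rm mon}$ be the largest number of edges of one colour at one vertex.

**Conjecture (Bollobás and Erdős [4]).** Every edge-colouring of $K_n$ with $\Delta_{\rm mon}<\lfloor n/2\rfloor$ has a properly coloured Hamilton cycle.

The conclusion was proved with $\lfloor n/2\rfloor$ replaced by $n/69$ in [4], by $n/17$ by Chen and Daykin [6], by $n/7$ by Shearer [13], and by $(1-1/\sqrt2-o(1))n$ by Alon and Gutin [1]. Böttcher, Kohayakawa and Procacci [5] obtained linear bounds for all spanning graphs of bounded degree. The best previous bound, $(1/2-o(1))n$, is due to Lo [11]. Behague, Di Braccio, Granet and Lo [3] recently extended this asymptotic result to incompatibility systems in dense, almost regular graphs.

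We prove the exact statement.

**Theorem 1.** There is $n_0$ such that, for $n\ge n_0$, every edge-colouring of $K_n$ with $\Delta_{\rm mon}<\lfloor n/2\rfloor$ has a properly coloured Hamilton cycle.

Our $n_0$ comes from the regularity lemma, and we do not settle the conjecture for smaller $n$. The first step of the proof, however, holds for all $n\ge10$.

**Theorem 2.** For $n\ge10$, every edge-colouring of $K_n$ with $\Delta_{\rm mon}<\lfloor n/2\rfloor$ has a properly coloured 2-factor.

By Bang-Jensen, Gutin and Yeo [2], an edge-coloured complete graph with a properly coloured 2-factor has a properly coloured Hamilton path. So the path version of the conjecture holds for all $n\ge10$.

We prove both theorems more generally, allowing an edge to have different colours at its two ends. Write $c_v(w)$ for the colour of $vw$ at $v$, and $d_v(a)$ for the number of edges with colour $a$ at $v$. A subgraph is properly coloured if, at each vertex $v$, its edges have distinct colours at $v$. Throughout, $d=(n-1)/2$. The hypothesis is equivalent to
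$$d_v(a)\le d-\tfrac12\qquad\text{for all }v,a. \tag{1}$$

### Sharpness

The following ordinary colourings have $\Delta_{\rm mon}=\lfloor n/2\rfloor$ and no properly coloured 2-factor. The first two are known. The third covers the remaining residue class.

* **$n\equiv1\pmod 4$** [4]. Colour a $d$-regular graph red and its complement blue. Every properly coloured cycle is even.
* **$n$ even** (Fujita and Magnant [8]; see [11]). Add a source to a regular tournament on $n-1$ vertices, and colour each edge by its head. Properly coloured cycles are directed, so they miss the source.
* **$n\equiv3\pmod4$, $n\ge7$.** Take a vertex $x$ and sets $V_1,V_2,V_3$ of the even sizes $d-1,d-1,2$. Read indices and colours modulo 3. Use colour $i+2$ between $V_i$ and $V_{i+1}$, and on a $(d-|V_{i+1}|)$-regular graph inside $V_i$. Use colour $i+1$ on the other edges inside $V_i\cup\{x\}$. Each vertex of $V_i$ meets exactly $d$ edges of each colour other than $i$. In a properly coloured 2-factor, colour $i$ would form a matching that covers the even set $V_{i+1}\cup V_{i+2}$ and misses $V_i$. So every colour would miss $x$.

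### Outline

Take a properly coloured 2-factor $F$ with as few cycles as possible. Condition (1) gives an exactly regular weighting of the possible connections between the $2n$ half-edges of $F$. This splits almost all half-edges into at most four well-connected classes (Section 3).

If we cut boundedly many edges of $F$, the resulting paths can be joined into one cycle, provided that their ends sum to zero in an abelian group generated by the classes (Section 4). The $\mathbb Z_2$-factors of this group record parity obstructions, as in the first example. A $\mathbb Z$-factor records an imbalance, as in the second. We avoid the parity obstructions by choosing among three edges of a cycle, and remove the imbalance by an exact count (Section 5).

Splitting a dense regular graph into a few well-connected parts and then balancing them is in the spirit of Kühn, Lo, Osthus and Staden [10].

### Tools

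**Gallai–Edmonds theorem** (see [12]). In a graph, let $D$ be the set of nodes missed by some maximum matching. Let $A$ be the set of nodes outside $D$ with a neighbour in $D$. Each component induced by $D$ is factor-critical, meaning that it has a perfect matching after any one node is deleted. The number of these components is $|A|$ plus the number of nodes missed by a maximum matching.

A pair $(X,Y)$ in a digraph is *$\varepsilon$-regular* if the density of arcs from $X'$ to $Y'$ is within $\varepsilon$ of that from $X$ to $Y$ whenever $X'\subseteq X$, $Y'\subseteq Y$, $|X'|\ge\varepsilon|X|$ and $|Y'|\ge\varepsilon|Y|$.

**Szemerédi's regularity lemma** (see [9]; we use the standard form for several digraphs). For each $\varepsilon>0$ there is $M$ with the following property. Given four digraphs on a common set of $n\ge M$ elements, that set has a partition $E_0,\dots,E_\ell$ with $1/\varepsilon\le\ell\le M$, $|E_0|\le\varepsilon n$ and $|E_1|=\dots=|E_\ell|$, such that all but $\varepsilon\ell^2$ pairs $(E_i,E_j)$ with distinct $i,j\ge1$ are $\varepsilon$-regular in all four digraphs.

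**Erdős's box theorem** [7]. Fix $r,t$ and $c>0$, and let $n$ be large. If $|X_1|,\dots,|X_r|\le n$, then every subset of $X_1\times\dots\times X_r$ of size at least $cn^r$ contains a product $Y_1\times\dots\times Y_r$ with all $|Y_i|=t$.

## 2. Proof of Theorem 2

We use a standard Tutte-type reduction to perfect matchings. By (1), each vertex $v$ sees $m_v\ge3$ colours. Its *gadget* consists of a *colour node* $(v,a)$ for each colour $a$ at $v$, and $m_v-2$ *dummy nodes*, each joined to all these colour nodes. For each edge $vw$ of $K_n$, add a *real edge* joining $(v,c_v(w))$ to $(w,c_w(v))$. The resulting graph has an even number of nodes. The real edges of any perfect matching give a properly coloured 2-factor.

Give each real edge weight 1. Give each edge from $(v,a)$ to a dummy weight $(d-d_v(a))/(m_v-2)$. Every node then has weighted degree $d$.

Suppose there is no perfect matching, and take $D,A$ from the Gallai–Edmonds theorem. For a component $T$ of $D$, let $\partial T$ be the weight of the edges leaving it. There are at least $|A|+2$ components, and $\sum_T\partial T\le d|A|$. Hence
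$$\sum_T(d-\partial T)\ge2d. \tag{2}$$

Call $T$ *deficient* if $\partial T<d$. Fix such a $T$. It is not a single dummy, so the set $U$ of vertices with a colour node in $T$ has size $t=t(T)\ge1$. For $v\in U$, let $i_v\le t-1$ count the real edges inside $T$ that meet the gadget of $v$. Let $b_v$ be the weight leaving $T$ from nodes of this gadget.

The dummies of $v$ are interchangeable by automorphisms, so $T$ contains all or none of them. If it contains all, then by factor-criticality it contains at least $m_v-1$ colour nodes of $v$. This leaves three cases.

* $T$ contains no dummy of $v$. Any node $(v,a)\in T$ shows that $b_v\ge d-i_v$ and $b_v\ge d-d_v(a)\ge1/2$.
* $T$ contains the whole gadget except one node $(v,a)$. Then $b_v=(2d-d_v(a)-i_v)+(d-d_v(a))$, where the first bracket is nonnegative. Again $b_v\ge d-i_v$ and $b_v\ge1/2$.
* $T$ contains the whole gadget. Then $b_v=2d-i_v\ge n-t$.

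It follows that
$$d>\partial T\ge\sum_{v\in U}(d-i_v)\ge t(d-t+1).$$
The last expression is at least $d$ when $1\le t\le d$. So $t>d$, that is, $t\ge n/2$. The display also gives $\sum_{v\in U}i_v>(t-1)d$. The real edges have $2dn$ ends in total, so
$$\sum_{T\text{ deficient}}(t(T)-1)<2n. \tag{3}$$

Call $T$ *special* if $t(T)=n$ and $T$ contains a whole gadget. At most one component is special. Every other deficient component has $\partial T\ge t/2>d/2$, and so contributes less than $d/2$ to (2). There are therefore at least five deficient components, or a special one and at least three others. In both cases the left side of (3) is at least $5n/2-5\ge2n$, a contradiction. ∎

## 3. Ports, classes and stubs

We now begin the proof of Theorem 1. Put
$$\eta=10^{-6},\qquad \rho=\eta^2/2400,\qquad \beta=\rho^2,\qquad \varepsilon=\beta^2\eta/24,$$
and let $n$ be sufficiently large.

If a vertex sees at least five colours, merge its two least frequent colours at that vertex. This preserves (1), since $2(n-1)/5\le d-1/2$, and creates no new properly coloured cycle. So we may assume that **every vertex sees at most four colours**.

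By Theorem 2 there is a properly coloured 2-factor. Fix one, $F$, with the fewest cycles, and orient its cycles.

### Ports

A *port at $v$* is a pair $p=(v,e)$, where $e$ is an edge of $F$ at $v$. Write $c(p)$ for the colour of $e$ at $v$, and put $d(p)=d_v(c(p))$. Let $p^*$ be the other port at $v$, and let $\bar p$ be the port at the other end of $e$. For a set $X$ of ports, let $\bar X=\{\bar p:p\in X\}$.

An edge $vw$ *fits* $p$ if $c_v(w)\ne c(p^*)$, so that it could replace $e$ at $v$. Every edge at $v$ fits at least one port at $v$. Ports at distinct vertices $v,w$ are *linked* if $vw$ fits both.

For a port $p$ at $v$, put $\theta(p,v)=0$, and for $w\ne v$ put
$$\theta(p,w)=\begin{cases}1&\text{if }c_v(w)=c(p),\\ 0&\text{if }c_v(w)=c(p^*),\\ \dfrac{d-d(p)}{2d-d(p)-d(p^*)}&\text{otherwise.}\end{cases}$$
By (1), these numbers lie in $[0,1]$. They satisfy $\sum_w\theta(p,w)=d$, and $\theta(p,w)+\theta(p^*,w)=1$ for $w\ne v$.

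For $p$ at $v$ and $q$ at $w$, define the symmetric *weight* $\omega(p,q)=\theta(p,w)\theta(q,v)$. It is positive only on linked pairs, and
$$\sum_{q\text{ at }w}\omega(p,q)=\theta(p,w),\qquad \sum_q\omega(p,q)=d,\qquad \sum_{p\text{ at }v}\ \sum_{q\text{ at }w}\omega(p,q)=1\quad(v\ne w). \tag{4}$$

### Classes

Draw an arc $p\to q$, of weight $\omega(p,\bar q)$, whenever $p$ and $\bar q$ are linked. Every port has in-weight and out-weight $d$. Also, $p\to q$ if and only if $\bar q\to\bar p$.

Each edge of $F$ has a head port and a tail port, so these arcs define four digraphs on $E(F)$. Apply the regularity lemma to them. Each part $E_i$ with $i\ge1$ gives two *clusters*: its head ports and its tail ports.

Define a reduced digraph on the clusters. Put $Q\to Q'$ if $Q,Q'$ come from different parts and $(Q,Q')$ is $\varepsilon$-regular of density at least $\beta$. Densities here ignore weights. Call the arcs in such pairs *covered*. At most $(4\beta+16\varepsilon)n^2\le5\beta n^2$ arcs are uncovered.

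Regard each strong component of the reduced digraph as a set of ports. Call it a *class* if it has at least $0.45n$ ports. There are at most four classes.

Since $Q\to Q'$ if and only if $\overline{Q'}\to\bar Q$, the set $\bar K$ is a class whenever $K$ is. Call $\{K,\bar K\}$ a *block*, and call $K$ *self-paired* if $K=\bar K$. An ordered pair $(p,q)$ of ports is *normal* if $p\in K$ and $q\in\bar K$ for some class $K$. Otherwise it is *abnormal*.

**Lemma 3.** The abnormal pairs have total weight at most $\eta^2n^2/4$.

*Proof.* We must bound the weight of the arcs that do not lie inside a class. Partition the ports into *pieces*: the strong components, and the single ports belonging to edges of $E_0$. Order the ports so that the pieces are intervals and all covered arcs between different pieces go forward.

At a cut between consecutive pieces, the backward weight is at most $5\beta n^2$. The forward weight is the same, because every port has equal in-weight and out-weight.

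Mark every $\lceil\rho n\rceil$-th port, and cut just before and just after each piece containing a mark. This makes at most $4/\rho$ cuts, which are crossed by weight at most $40\rho n^2$ in total. Each resulting interval is a single piece or has at most $\rho n$ ports. So the arcs between different pieces have total weight at most $42\rho n^2$.

A port in no class sends weight at least $d-0.45n\ge0.04n$ out of its piece. There are therefore at most $1050\rho n$ such ports, and their total out-weight is at most $525\rho n^2$. Finally, $567\rho\le\eta^2/4$. ∎

Call a vertex *typical* if, for each of its ports $p$, the abnormal pairs $(p,q)$ have total weight at most $\eta n$. At most $\eta n/4$ vertices are atypical.

Both ports of a typical vertex lie in classes. The set of these one or two classes is its *type*. A type is *common* if at least $\eta n$ vertices have it. There are at most ten types, so all but $11\eta n$ vertices have a common type. In particular, every class belongs to a common type.

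**Lemma 4.**

(a) If $\tau,\tau'$ are common types, possibly equal, then $\bar K\in\tau'$ for some $K\in\tau$.

(b) Join two blocks if some common type meets both. The resulting graph on the blocks is connected.

(c) There are at most three blocks, and at most one of them consists of two classes.

*Proof.* By (4), the pairs of ports from vertices of type $\tau$ to vertices of type $\tau'$ have total weight at least $\eta n(\eta n-1)$. By Lemma 3, one of these pairs is normal. This proves (a).

Every block meets a common type, and by (a) any two common types meet a common block. This proves (b).

If (c) fails, there are four classes, and either none or all of them are self-paired. If none is, then (a) with $\tau=\tau'$ shows that every common type is a block. This contradicts (b). If all are, the common types are pairwise intersecting sets of size at most two that cover four classes. They therefore share a class, which has at least $(1-11\eta)n$ ports. With the other three classes, this gives more than $2n$ ports, a contradiction. ∎

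### Stubs

For a vertex $v$, a colour $a$ at $v$ and a class $K$, let
$$N(v,a,K)=\{q\in\bar K:\ q\text{ is at a vertex }w\ne v,\ c_v(w)=a,\text{ and }vw\text{ fits }q\}.$$
Call $s=(v,a,K)$ a *stub* at $v$, of colour $a$ and class $K$, if $|N(s)|\ge\eta n$. A stub will stand for an edge at $v$ whose other end is still to be chosen.

For fixed $v$ there are at most 16 triples $(v,a,K)$. Discarding the atypical vertices, and the vertices with a port in $N(v,a,K)$ for some non-stub $(v,a,K)$, gives the following.

> **(∗)** For each $v$, all but at most $17\eta n$ vertices $w\ne v$ have this property: every port at $w$ that $vw$ fits lies in $\bar K$ for some stub $(v,c_v(w),K)$.

**Lemma 5.**

(a) Every vertex has two stubs of different colours.

(b) Let $v$ be typical, with ports $p\in K$ and $p^*\in K'$. There are stubs $(v,a,K)$ and $(v,a',K')$ with $a\ne a'$, $a\ne c(p^*)$ and $a'\ne c(p)$. Moreover, if $d(p)\ge n/4$, then $(v,c(p),K)$ is a stub.

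*Proof.* By (∗), all but $17\eta n$ edges at $v$ have the colour of a stub at $v$. With (1), this gives (a).

For (b), let $A$ be the set of colours $a\ne c(p^*)$ for which $(v,a,K)$ is a stub. By (4) and typicality,
$$\sum_{w:\ c_v(w)\notin A}\theta(p,w)\le\eta n+4\eta n.$$
The first term accounts for abnormal pairs, and the second for the sets $N(v,a,K)$ of size less than $\eta n$. Hence $A$ is nonempty, and $c(p)\in A$ if $d(p)\ge n/4$.

Define $A'$ in the same way for $p^*$. If $A=A'=\{a\}$, then $d_v(a)\ge2(d-5\eta n)$, contrary to (1). So $A$ and $A'$ have distinct representatives. ∎

At each typical vertex, fix stubs as in (b), and call them the *natural stubs* of $p$ and $p^*$.

### Frames

A *frame* $(H,S)$ consists of a spanning subgraph $H$ of $K_n$ and a set $S$ of stubs, subject to one condition. The *slots* at $v$ are the edges of $H$ at $v$ and the stubs of $S$ at $v$. We require that every vertex $v$ has exactly two slots, and that they have different colours at $v$.

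Thus $(F,\emptyset)$ is a frame. A vertex is *touched* if its slots are not its two edges of $F$.

Let $\Gamma$ be the abelian group generated by the classes, with the relations $K+\bar K=0$. It is a direct sum over the blocks. A block with one class contributes $\mathbb Z_2$, and a block with two classes contributes $\mathbb Z$. The *value* of a frame is the sum in $\Gamma$ of the classes of its stubs. The value is zero exactly when the stubs can be split into pairs with classes of the form $K,\bar K$.

## 4. Completing a frame

Call a frame *connected* if the following graph on the set of all blocks is connected: two blocks are adjacent if some vertex carries a stub of $S$ from each.

**Lemma 6.** Let $(H,S)$ be a connected frame of value zero with at most 100 touched vertices. If $H$ has $h$ cycles, then there is a properly coloured 2-factor with at most $h+1$ cycles.

*Proof.* **Step 1: a pattern.** Choose a representative class in each block. Split $S$ into at most 100 ordered pairs $(s,s')$, where $s$ has a representative class $K$ and $s'$ has class $\bar K$. Both $\overline{N(s)}$ and $N(s')$ lie in $K$. Each of them contains at least an $\eta/2$ fraction of some cluster of $K$.

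For each representative $K$, take a closed walk of length at least three in its strong component. Choose it to visit the clusters just found, at a separate position $u_s$ for each stub $s$ of the block. Regard the positions on each walk as a directed cycle. Let $J$ be the disjoint union of these cycles, and write $u^+$ and $u^-$ for the successor and predecessor of $u$. We can take $|J|$ bounded independently of $n$.

Let $X_u$ be the cluster at position $u$. For each pair $(s,s')$, replace $X_{u_s}$ by its intersection with $\overline{N(s)}$, and $X_{u_{s'}}$ by its intersection with $N(s')$.

Let $f(u)$ be 3 plus the number of pairs $(s,s')$ for which the directed path in $J$ from $u_s$ to $u_{s'}$ uses the arc $uu^+$. Then $f(u)-f(u^-)$ equals $1$ at the position of a first stub $s$, equals $-1$ at the position of a second stub $s'$, and is zero elsewhere. Put $g(u)=\max\{f(u^-),f(u)\}$, so that $3\le g(u)\le103$.

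**Step 2: a blow-up of the pattern.** There are $\Omega(n^{|J|})$ tuples $(p_u)_{u\in J}$ with $p_u\in X_u$ and $p_u\to p_{u^+}$ for all $u$. To see this, let $z$ be the cluster size, and choose the ports one at a time, keeping a candidate set for each unfilled position. By regularity, all but $2\varepsilon z$ choices keep at least a $\beta/2$ fraction of each neighbouring candidate set. Each position has two neighbours, so the candidate sets always have size at least $(\beta/2)^2(\eta/2)z=3\varepsilon z$. This leaves at least $\varepsilon z$ choices at each step.

Discard the $O(n^{|J|-1})$ tuples in which the $F$-edges of two of the ports meet, or one of these edges meets a touched vertex. The box theorem gives sets $Y_u\subseteq X_u$, of any prescribed constant size, whose product consists of remaining tuples. In particular, every port of $Y_u$ is linked to every port of $\bar Y_{u^+}$.

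List the edges of $F$ cycle by cycle, following the orientation of each cycle. At most 200 edges meet touched vertices, and they split the rest of the list into at most 201 intervals. Shrink each $Y_u$ so that its edges are pairwise vertex-disjoint and lie in one interval. We may assume that still $|Y_u|\ge103|J|$.

Now scan the list. As soon as 103 edges of some unfinished $Y_u$ have been seen since the previous stop, stop. Keep the ports of $g(u)$ of these edges, discard the rest of $Y_u$, and declare $Y_u$ finished. Each round passes at most 103 edges of any unfinished set, so every set is eventually finished. We now have the following.

* $|Y_u|=g(u)$ for every $u$.
* All chosen edges are pairwise vertex-disjoint and have untouched ends.
* No edge listed between two edges of $Y_u$ meets a touched vertex or is chosen for another position.

Delete the chosen edges from $H$, obtaining $H^-$.

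*For each $u$, some path of $H^-$ joins the vertex of a port in $Y_u$ to the vertex of a port in $\bar Y_u$.* Indeed, let $e_1,e_2,e_3$ be the first three edges of $Y_u$ in the list. If $e_i$ and $e_{i+1}$ lie on the same cycle of $F$ for some $i\in\{1,2\}$, take the path from the head of $e_i$ to the tail of $e_{i+1}$. This works because $Y_u$ consists only of head ports or only of tail ports. Otherwise, the whole cycle containing $e_2$ is listed between $e_1$ and $e_3$, and we take that cycle minus $e_2$.

**Step 3: reconnecting.** A *completion* pairs up the stubs of $S$ and the ports of the chosen edges as follows.

* For each $u$, it matches $f(u)$ ports of $Y_u$ to $f(u)$ ports of $\bar Y_{u^+}$.
* For each pair $(s,s')$, it matches $s$ to the remaining port of $\bar Y_{u_s}$, and $s'$ to the remaining port of $Y_{u_{s'}}$.

Completions exist by the definition of $g$. Given one, add the corresponding edges of $K_n$ to $H^-$. Each new edge fits the ports it uses. It also has the colour of any stub it uses, since $\bar Y_{u_s}\subseteq N(s)$ and $Y_{u_{s'}}\subseteq N(s')$. So every vertex has two edges, with different colours at that vertex. In particular no edge is repeated, and we have a properly coloured 2-factor.

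Take a completion with the fewest cycles. If two ports of the same $Y_u$ lay on different cycles, exchanging their partners would give a completion in which these cycles are merged. So all ports of $Y_u$ lie on one cycle. The same holds for $\bar Y_u$.

By the path found in Step 2, $Y_u$ and $\bar Y_u$ lie on the same cycle. Since $f(u)>0$, so does $\bar Y_{u^+}$. Hence all new edges belonging to one block lie on one cycle. Since the frame is connected, all new edges lie on one cycle. Every other cycle is a cycle of $H$. ∎

## 5. Changing the value of a frame

Suppose we are given a frame and, at every vertex, two stubs of different colours. Assign these two stubs to the two slots at that vertex so that each stub differs in colour from the *other* slot. This is possible: if one of the two assignments fails, the other works. After any subset of the slots is replaced by the assigned stubs, the colours at each vertex are still distinct.

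A *move* is one of the following operations.

* Replace a stub of the frame by the stub assigned to that slot.
* Delete an edge of $H$, and insert the stubs assigned to its two slots.

Each slot belongs to exactly one move, and performing any set of moves gives a frame. The *gain* of a move is the change it makes to the value. Since $-K=\bar K$, every gain is a sum of two classes.

The next lemma uses the exact bound (1).

**Lemma 7.** Suppose $I$ is a class with $I\ne\bar I$. Let $(H,S)$ be a frame of value $2jI$, where $j\ge1$. Then there is a frame $(H',S')$ of value $2(j-1)I$, with at most 18 more touched vertices, such that every cycle of $H'$ is a cycle of $H$.

*Proof.* By Lemma 4(c), the classes other than $I,\bar I$ are self-paired, and there are at most two of them. Let $\varphi:\Gamma\to\mathbb Z$ be the homomorphism with $\varphi(I)=1$, $\varphi(\bar I)=-1$ and $\varphi=0$ on the other classes. Define $\varphi$ on stubs and ports through their classes, and put $\varphi(q)=0$ if the port $q$ is in no class. Since $|I|=|\bar I|$,
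$$\sum_q\varphi(q)=0. \tag{5}$$

At each vertex $v$, choose a stub $s_1(v)$ minimising $\varphi$, and let $a(v)$ be its colour. Choose $s_2(v)$ minimising $\varphi$ among the stubs at $v$ of other colours. These exist by Lemma 5(a). Put
$$y_i(v)=\varphi(s_i(v)),\qquad k=\sum_v\bigl(y_1(v)+y_2(v)\bigr).$$

**Step 1: trying moves.** Define moves using the stubs $s_1(v),s_2(v)$. The values of $\varphi$ on their gains sum to $k-2j$.

A gain with $\varphi=-2$ equals $-2I$. A gain with $\varphi=-1$ equals $-I+L$ for a self-paired class $L$. Among any three gains with $\varphi=-1$, two are therefore equal, and these two sum to $-2I$.

So one or two moves prove the lemma unless no gain has $\varphi=-2$ and at most two moves have gains with $\varphi=-1$. Assume this from now on. Then $k-2j\ge-2$, and at most $k-2j+2$ moves have gains with $\varphi>0$. Hence
$$k\ge0,\quad\text{and at most }k+2\text{ moves have gains with }\varphi\ne0. \tag{6}$$

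For $w\ne v$, let $s(v,w)=s_1(v)$ if $c_v(w)=a(v)$, and let $s(v,w)=s_2(v)$ otherwise. If the slots at $v$ are $s_1(v)$ and $s_2(v)$, then replacing $s(v,w)$ by the edge $vw$ keeps their colours distinct.

Put $\psi_v(w)=\varphi(s(v,w))$. Call the edge $vw$ *useful* if $\psi_v(w)+\psi_w(v)>0$. By (1),
$$\sum_{w\ne v}\psi_v(w)\ge d\bigl(y_1(v)+y_2(v)\bigr)+\tfrac12\bigl(y_2(v)-y_1(v)\bigr). \tag{7}$$

**Step 2: every vertex meets at most $200\eta n$ useful edges.** Let $\mu_w(v)$ be the largest value of $\varphi$ on a port at $w$ that $vw$ fits. Every stub at $v$ of colour $c_v(w)$ has $\varphi\ge\psi_v(w)$. So (∗) gives, for each $v$,
$$\psi_v(w)+\mu_w(v)\le0\quad\text{for all but at most }17\eta n\text{ vertices }w\ne v. \tag{8}$$
We will show that the functions $\psi_w$ and $\mu_w$ are identical for almost all $w$.

Name the ports at $w$ as $p_w,q_w$ so that $\delta_w:=\varphi(q_w)-\varphi(p_w)\ge0$. Then $\mu_w(v)=\varphi(p_w)$ if $c_w(v)=c(p_w)$, and $\mu_w(v)=\varphi(q_w)$ otherwise. Thus
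$$\sum_{v\ne w}\mu_w(v)=d\bigl(\varphi(p_w)+\varphi(q_w)\bigr)+\bigl(d-d(p_w)\bigr)\delta_w.$$
Sum $\psi_v(w)+\mu_w(v)$ over all ordered pairs of distinct vertices. Each term is at most 2, so (5), (7) and (8) give
$$dk+\sum_w\bigl(d-d(p_w)\bigr)\delta_w\le34\eta n^2.$$
All terms on the left are nonnegative. Hence at most $170\eta n$ vertices $w$ have both $\delta_w>0$ and $d(p_w)<n/4$.

If $w$ is typical, its natural stubs show that $y_1(w)\le\varphi(p_w)$ and $y_2(w)\le\varphi(q_w)$. On the other hand,
$$\sum_w\bigl(y_1(w)+y_2(w)-\varphi(p_w)-\varphi(q_w)\bigr)=k\ge0,$$
and each atypical vertex contributes at most 4 to this sum. So both inequalities are equalities for all but $\eta n$ typical vertices.

Call $w$ *plain* if

* $w$ is typical,
* $y_1(w)=\varphi(p_w)$ and $y_2(w)=\varphi(q_w)$, and
* $\delta_w=0$ or $d(p_w)\ge n/4$.

All but $172\eta n$ vertices are plain.

Let $w$ be plain. If $\delta_w=0$, then $\psi_w$ and $\mu_w$ are the same constant function. If $\delta_w>0$, Lemma 5(b) gives a stub at $w$ of colour $c(p_w)$ with $\varphi=y_1(w)<y_2(w)$. This forces $a(w)=c(p_w)$, so again $\psi_w=\mu_w$.

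By (8), each vertex therefore meets at most $17\eta n+172\eta n\le200\eta n$ useful edges.

**Step 3: there are at least $(k+1)n/10$ useful edges.** By Lemma 4(a), the type $\{I\}$ is not common. Since $|I|\ge0.45n$, at least $0.4n$ plain vertices have exactly one port in $I$. Each of them has $y_2-y_1\ge1$. Summing (7) gives
$$\sum_{vw\in E(K_n)}\bigl(\psi_v(w)+\psi_w(v)\bigr)\ge dk+0.2n\ge(k+1)n/5.$$
Each term is at most 2, and only useful edges give positive terms. The claim follows.

**Step 4: inserting useful edges.** A gain with $\varphi=0$ is either zero or the sum $L+L'$ of the two distinct self-paired classes, if there are two. Call a move with gain $L+L'$ *odd*.

Let $Z$ be the set of vertices involved in moves whose gains have $\varphi\ne0$. If there are at most eight odd moves, add their vertices to $Z$ as well. By (6), $|Z|\le2k+20$. Since
$$(2k+24)\cdot200\eta n<(k+1)n/10,$$
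Steps 2 and 3 let us greedily choose three disjoint useful edges avoiding $Z$.

For a useful edge $vw$, the classes of $s(v,w)$ and $s(w,v)$ sum to $2I$, or to $I+L$ with $L$ self-paired. So among our three edges there is a set $B$ of one or two edges for which these sums total $2I$.

Perform all moves involving an end of an edge of $B$. There are at most eight, and their total gain is $0$ or $L+L'$. In the second case, an odd move involves a vertex outside $Z$, so there are at least nine odd moves. We then perform one more odd move. In both cases the value is again $2jI$.

Each end $v$ of an edge of $B$ now has the slots $s_1(v),s_2(v)$. For each $vw\in B$, replace $s(v,w)$ and $s(w,v)$ by the edge $vw$. This gives a frame $(H',S')$ of value $2(j-1)I$. Each added edge is a component of $H'$, so no cycle is created. Only vertices involved in the at most nine moves were changed. ∎

## 6. Proof of Theorem 1

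Suppose that $F$ has $r\ge2$ cycles, and let $C$ be a shortest one.

**Breaking $C$.** Use Lemma 5(a) to define moves for the frame $(F,\emptyset)$. Consider the moves deleting three distinct edges of $C$. We have $\Gamma/2\Gamma\cong\mathbb F_2^b$, where $b\le3$ is the number of blocks. Each gain is a sum of two classes, so its image lies in the subspace of vectors of even weight. This subspace has dimension at most two. Some nonempty subset of the three moves therefore has total gain in $2\Gamma$. Perform these moves.

If every class is self-paired, then $2\Gamma=0$ and the frame has value zero. Otherwise its value is $2jI$, where $I\ne\bar I$ and $|j|\le3$. Exchanging the names of $I$ and $\bar I$ if necessary, we may assume $j\ge0$. Apply Lemma 7 exactly $j$ times.

In both cases we obtain a frame of value zero with at most $6+3\cdot18=60$ touched vertices. All its cycles are cycles of $F$ other than $C$.

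**Making the frame connected.** Take a spanning tree of the graph in Lemma 4(b). It has at most two edges, each given by a common type. For each of these types in turn, choose a vertex $v$ of that type such that $v$ and its two neighbours in $F$ are typical and untouched. This is possible because at least $\eta n$ vertices have the type, at most $\eta n/2$ vertices have an atypical neighbour in $F$, and only boundedly many are touched.

Delete the two edges of $F$ at $v$, and insert the natural stubs of their four ports. By Lemma 5(b), the result is a frame. The two ports of each deleted edge have classes of the form $K,\bar K$, so the value remains zero. After this has been done for each edge of the tree, the frame is connected.

**Breaking a second cycle.** At least $n/2$ edges of $F$ lie outside $C$. Choose one whose ends are typical and untouched. Delete it and insert the natural stubs of its two ports.

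We now have a connected frame of value zero with at most 68 touched vertices and at most $r-2$ cycles. Lemma 6 gives a properly coloured 2-factor with at most $r-1$ cycles, contradicting the choice of $F$. Hence $F$ is a Hamilton cycle. ∎
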